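# The $T\bar T$ operator and logarithmic corrections in two-dimensional Ising models with extended interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the square-lattice Ising model with an arbitrary weak, even, finite-range perturbation. We prove that its free energy has an expansion to all orders in terms $t^n\log^p|t|$ with $2p\le n$, and that the coefficients are the same in both phases. The leading logarithms form a geometric series fixed by one number, the coupling of the irrelevant operator $T\bar T$. We compute this coupling for second-neighbor, third-neighbor and four-spin interactions. It vanishes on the free-fermion surface and is generically nonzero. Thus the cancellation of $T\bar T$ found in the nearest-neighbor model does not survive extended interactions.

## 1. Introduction

Corrections to scaling in the nearest-neighbor Ising model are unusually simple [1]. Caselle, Hasenbusch, Pelissetto and Vicari [2] classified the possible irrelevant operators by conformal field theory. They concluded that the scaling field of the leading scalar one, $T\bar T$, vanishes at the critical point (their conjecture (d0)). They left two problems open. One is whether the cancellation persists for extended interactions. The other is the treatment of the resonances: their scaling Ansatz contains a single logarithm, whereas all powers of the logarithm occur in the susceptibility [3]. Later series work [4] gave strong evidence against their stronger conjecture that all scalar operators are absent, but it also concerned solvable lattices.

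For nonintegrable models, the rigorous results known to us concern the leading critical behavior. Following Pinson and Spencer [5], fermionic renormalization-group (RG) methods have established the logarithmic divergence of the specific heat, the scaling limit of the energy correlations and the central charge [6–8]. Conformal universality of spin correlations is the subject of [9]. These results do not identify the irrelevant operators. In continuum field theory, Zamolodchikov observed that $T\bar T$ should produce a correction proportional to the square of the singular free energy [10], and the vacuum energy along the $T\bar T$ flow was found in [11].

Here we solve both problems for the zero-field free energy at weak coupling, without assuming a scaling Ansatz. The main findings are these.

- The free energy has a complete expansion in $t^n\log^p|t|$, $2p\le n$, where $t=\beta-\beta_c$.
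- Its leading logarithms sum to $X/(1+\pi^2gX)$, where $X$ is the Onsager singularity and $g$ is the coupling of $T\bar T$. This is the formula of [11], now obtained in a lattice model in which all other irrelevant operators are present as well.
- Conjecture (d0) fails generically. A second-neighbor coupling $K_2$, for instance, gives $g=8K_2^2/\pi^2+O(K_2^3)$.

Several tools are taken from earlier work. The convergent multiscale bounds follow [7, 12], and the flow equation is Polchinski's [13]. It is a known principle of effective field theory that leading logarithms obey a one-loop equation [14]. The geometric form of the $T\bar T$-deformed fermion action appears in [15], and one-loop calculations for related models are in [16].

Section 2 states the results and introduces the fermions. Section 3 contains the nonperturbative estimates, and Sec. 4 derives the expansion. The leading logarithms are summed in Sec. 5, and $g$ is computed in Sec. 6. Section 7 lists open problems.

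## 2. The Ising model with extended interactions

### 2.1 Definitions and results

Fix finite sets $X_1,\dots,X_d\subset\mathbb Z^2$ of even cardinality, and put $\sigma_X=\prod_{x\in X}\sigma_x$. On the $L\times L$ torus let

$$
Z=\sum_\sigma\exp\Big(\beta\sum_{\langle xy\rangle}\sigma_x\sigma_y+\sum_{i=1}^d\lambda_i\sum_x\sigma_{X_i+x}\Big),\qquad F(\beta,\lambda)=\lim_{L\to\infty}L^{-2}\log Z .
$$

We assume no rotation or reflection symmetry, and no sign for the $\lambda_i$. Write $\beta_0=\frac12\log(1+\sqrt2)$.

**Theorem 1.** *There are $\lambda_0,t_0>0$ and analytic functions $\beta_c(\lambda)$, $f_{n,p}(\lambda)$ on $|\lambda|<\lambda_0$ with the following properties. The function $F(\beta_c+t,\lambda)$ is analytic for $0<|t|<t_0$. For every $N$ and for both signs of $t$,*

$$
F(\beta_c+t,\lambda)=\sum_{n=0}^N\ \sum_{p=0}^{\lfloor n/2\rfloor}f_{n,p}(\lambda)\,t^n\log^p|t|+O(|t|^{N+1/2}).\tag{2.1}
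$$

*The expansion is uniform in $\lambda$ and may be differentiated any number of times in $t$ and $\lambda$. Moreover $\beta_c(0)=\beta_0$ and $f_{2,1}(0)=-4/\pi$.*

Let $g(\lambda)$ be the coefficient of $T\bar T$ in the infrared effective action at the critical point. It is defined precisely in Sec. 5.1 and represents the critical value of the scaling field $u_{T\bar T}$ of [2].

**Theorem 2.** *For all $p\ge1$,*

$$
f_{2p,p}=f_{2,1}\,(-\pi^2g\,f_{2,1})^{p-1}.\tag{2.2}
$$

*In particular $g$ is analytic, and the bound $2p\le n$ is attained for every $p$ when $g\ne0$.*

Let $K_2$ couple diagonal neighbors, $K_3$ couple spins at distance two along an axis, and $K_4$ couple the four spins of a plaquette.

**Theorem 3.** *For this family,*

$$
g=\frac4{\pi^2}(K_4+2K_3)+O(|K|^2).\tag{2.3}
$$

*If $K_3=0$, then*

$$
g=\Big(K_4+\tfrac14\log\cosh4K_2\Big)\Big(\frac4{\pi^2}+O(|K|)\Big).\tag{2.4}
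$$

Thus, for $K_3=0$ and small couplings, (d0) holds if and only if the free-fermion condition $e^{4K_4}\cosh4K_2=1$ holds.

When the physical temperature varies, $\lambda$ is proportional to $\beta$. Then $t$ is an analytic function of $T-T_c$ with nonzero derivative, so (2.1) and (2.2) keep their form.

### 2.2 Fermionic representation

Describe a configuration by the set $\omega$ of dual edges separating unequal spins. Each $\sigma_X$ is a product of nearest-neighbor bond variables. The weight of $\omega$ therefore has the form

$$
e^{cL^2}\prod_{\emptyset\ne A\subset\omega}e^{\phi(A)},
$$

where $\phi$ has finite range, $\phi(\{e\})=-2\beta+O(\lambda)$, and $\phi(A)=O(\lambda)$ for $|A|\ge2$. We use the same formula for all edge sets $\omega$.

Place Grassmann variables $\bar H,H,\bar V,V$ on each dual site. Let $E_e=\bar H_xH_{x+e_1}$ on horizontal edges and $E_e=\bar V_xV_{x+e_2}$ on vertical ones, and put

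$$
S_0=\sum_x(\bar HH+\bar VV+\bar V\bar H+V\bar H+H\bar V+VH)_x,\qquad E^\omega=\prod_{e\in\omega}E_e .
$$

We use the Pfaffian solution in the following form [17]. For each of the four periodic or antiperiodic boundary conditions $\alpha$, the integral $\int e^{S_0}E^\omega$ vanishes unless $\omega$ is an even subgraph. In that case it is a sign depending only on $\alpha$ and on the homology class of $\omega$. These signs form an invertible $4\times4$ matrix.

The $E_e$ commute and have square zero. The Mayer expansion therefore gives

$$
\sum_\omega E^\omega\prod_{A\subset\omega}e^{\phi(A)}=\exp\sum_Yu(Y)E^Y,\qquad u(Y)=\prod_{e\in Y}e^{\phi(\{e\})}\sum_{\mathcal H}\prod_{A\in\mathcal H}(e^{\phi(A)}-1).
$$

Here $\mathcal H$ runs over connected families of subsets of $Y$, each of size at least two, that cover $Y$. For $|Y|=1$ it is the empty family. Since $\phi$ has finite range, $Y$ is connected at bounded range and

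$$
|u(Y)|\le C^{|Y|}|\lambda|^{\max(1,c|Y|)}\qquad(|Y|\ge2).\tag{2.5}
$$

Set $\zeta=e^{-2\beta}$ and $U=\sum_Yu(Y)E^Y-\zeta\sum_eE_e$, and define

$$
Z_\alpha=e^{cL^2}\int\exp\Big(S_0+\zeta\sum_eE_e+U\Big).
$$

The four homology classes correspond to periodic or antiperiodic boundary conditions for the spins, and all of them have free energy $F$. Hence

$$
F=\lim_{L\to\infty} L^{-2}\log\max_\alpha|Z_\alpha|.\tag{2.6}
$$

Put $a_\pm=1+\zeta e^{\pm ik_1}$, $b_\pm=1+\zeta e^{\pm ik_2}$ and $s_\pm=b_+^{-1}\pm b_-^{-1}$. The $(\bar V,V)$ block of the quadratic form has determinant $b_+b_-\ne0$. Its Schur complement, acting on the two-component field $\psi=(\bar H,H)$, is

$$
D^0(k,\beta)=\begin{pmatrix}s_-&a_+-s_+\\ s_+-a_-&-s_-\end{pmatrix},\qquad
\det D^0=\frac{(1+\zeta^2)^2-2\zeta(1-\zeta^2)(\cos k_1+\cos k_2)}{b_+b_-}.
$$

For real $k$ and $\beta$ near $\beta_0$, the determinant vanishes only at $k=0$, $\beta=\beta_0$. There

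$$
D^0(k,\beta_0+t)=(\sqrt2-1)\begin{pmatrix}-ik_2&ik_1-4t\\ ik_1+4t&ik_2\end{pmatrix}+O(|k|^2+t^2).\tag{2.7}
$$

## 3. Renormalization-group analysis

In this section $\lambda$ may be complex.

### 3.1 One integration step

For $0<\Lambda\le1$, let $\Psi_A$ denote the six rescaled fields $\Lambda^{-1/2}\psi_a$ and $\Lambda^{-3/2}\nabla_\mu\psi_a$, where $\nabla_\mu$ is the lattice difference. We write an even, translation-invariant action as

$$
W=\Lambda^2\sum_{n\ge2}\sum_{A,x}w_n(A,x)\Psi_{A_1}(x_1)\cdots\Psi_{A_n}(x_n),
$$

and record constants separately. Its norm is

$$
\|W\|_{\Lambda,h}=\inf\sum_nh^n\sum_A\sum_{x:\,x_1=0}|w_n(A,x)|\,e^{\sqrt{\Lambda T(x)}}.
$$

The infimum is over all representations of $W$, and $T(x)$ is the length of the shortest lattice tree containing $x_1,\dots,x_n$.

Let $\Gamma$ be a covariance for the fields $\Psi_A$. Suppose that its entries are scalar products of vectors of length at most $\gamma$, and that

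$$
\Lambda^2\sum_x|\Gamma_{AB}(x)|e^{\sqrt{\Lambda|x|}}\le\alpha_\Gamma .
$$

One may take $\gamma^2=C\max_{A,B}\int|\hat\Gamma_{AB}(k)|\,d^2k$. Let $\mathcal T(W)=\log\int d\mu_\Gamma(\varphi)\,e^{W(\psi+\varphi)}$, and let $\mathcal T_s$ be its part of degree $s$ in $W$.

**Lemma 1.** *If $h\ge2(\gamma+2)$, then $\|\mathcal T_s(W)\|_{\Lambda,h/2}\le\alpha_\Gamma^{s-1}\|W\|_{\Lambda,h}^s$. The constant per site is bounded by $\Lambda^2$ times the same quantity.*

*Proof.* We use the tree formula for fermionic truncated expectations [18, 7, 12]. It expresses the truncated expectation of $s$ monomials as a sum over sets of $s-1$ contractions that join them into a tree. Each summand is the product of these covariances and an average of Pfaffians of the remaining contracted fields. A Pfaffian involving $n$ fields is bounded by $\gamma^n$.

For $s\ge2$ there are $(s-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. At a vertex with $n_i$ legs, the tree legs can be chosen in $n_i!/(n_i-d_i)!$ ways. Every other leg is external or enters the Pfaffian, and so contributes $h/2+\gamma$. Summation over positions gives a factor $\alpha_\Gamma\Lambda^{-2}$ per tree line, because $\sqrt T$ is subadditive. The factor $(s-2)!$ is compensated by $1/s!$. Finally,

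$$
\sum_dd\binom nd(h/2+\gamma)^{n-d}\le(h/2+\gamma+2)^n\le h^n .
$$

For $s=1$ only the Pfaffian bound is needed. ∎

This also controls the thermodynamic limit. On the torus, lift the tree lines to the plane. The result is the periodization of the same tree formula, with periodized covariances in the Pfaffians. These converge pointwise and have uniformly bounded Gram constants. By dominated convergence, any fixed finite sequence of steps converges in norm as $L\to\infty$, for each boundary condition. Winding clusters in $U$ have size at least $cL$ and disappear by (2.5).

We first shift $(\bar V,V)$ so as to decouple the quadratic form, and then integrate out these fields. The shift and the covariance have exponentially decaying kernels. By (2.5) and Lemma 1, we obtain an action $\frac12\psi D^0\psi+W^{\rm in}(\psi)$ and an analytic constant. The interaction $W^{\rm in}$ is analytic in $(\beta,\lambda)$. For any fixed $h$ and small $\lambda$, it satisfies $\|W^{\rm in}\|_{1,h}\le C|\lambda|$.

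### 3.2 The critical trajectory

Let $\epsilon$ be the antisymmetric unit matrix. Introduce seven small parameters $r$, consisting of a scalar $r_0$ and two symmetric matrices $r_1,r_2$, and put

$$
D(k,t)=D^0(k,\beta_0+t)+r_0t\,\epsilon+ir_1\sin k_1+ir_2\sin k_2 .
$$

By (2.7), $|\det D|\ge c(|k|^2+t^2)$ for real $k$ and small real $t$. Also $\|D^{-1}\|\le C/|k|$ for complex $|t|\le c|k|$.

At $\beta=\beta_c+t$, with $\beta_c$ still to be chosen, the action is $\frac12\psi D\psi+W^{(0)}$, where

$$
W^{(0)}=W^{\rm in}+\tfrac12\psi\big[D^0(\beta_c+t)-D(t)\big]\psi .
$$

Choose an even cutoff $\chi$ of Gevrey class $3/2$, equal to $1$ for $|k|\le1/2$ and to $0$ for $|k|\ge1$. Put $\chi_\Lambda(k)=\chi(k/\Lambda)$ for $\Lambda<1$, and $\chi_1=1$. For a large constant $M$, let $\Lambda_j=M^{-j}$. The action $W^{(j+1)}$ is obtained from $W^{(j)}$ by integrating with covariance $(\chi_{\Lambda_j}-\chi_{\Lambda_{j+1}})D^{-1}$.

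With $\rho=c/4M$, this covariance is analytic for $|t|<2\rho\Lambda_j$. Its Gram constant is independent of $j$ and $M$, since $\Lambda^{-1}\int_{|k|\le\Lambda}d^2k/|k|$ is bounded. Gevrey regularity gives $\alpha_\Gamma\le C_M$. For actions analytic in that disc, define

$$
\|W\|_j=\sup_{|t|<2\rho\Lambda_j}\|W\|_{\Lambda_j,h_j},\qquad h_j=2(\gamma+2)M^{j/8}.
$$

Let $\|W\|'_j$ be the same norm with $h_j/2$ in place of $h_j$.

Let $\mathcal LW$ be the quadratic action whose symbol

$$
\nu\epsilon+\nu_0t\epsilon+i\nu_1\sin k_1+i\nu_2\sin k_2
$$

agrees to first order in $(k,t)$ with the quadratic part of $W$. Here $\nu_1,\nu_2$ are symmetric matrices. Moment bounds and Cauchy's estimate show that $\mathcal L$ is bounded and that

$$
\|\mathcal LW\|_j\asymp h_j^2\big(|\nu|/\Lambda_j+\rho|\nu_0|+|\nu_1|+|\nu_2|\big),\tag{3.1}
$$

with constants independent of $j$ and $M$.

**Lemma 2.** *If $\mathcal LW=0$ and $M$ is large, then $\|W\|_{j+1}\le CM^{-1/4}\|W\|_j'$, with $C$ independent of $M$.*

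*Proof.* The change of norm multiplies a monomial with $n$ fields, $b$ of which are gradients, by at most

$$
(2M^{1/8})^nM^{2-n/2-b}.\tag{3.2}
$$

For $n\ge6$ this is at most $64M^{-1/4}$.

In the other cases we move fields along shortest paths, writing $\psi(x')=\psi(x)+\sum\pm\nabla\psi$. Each move costs a factor $C(1+\Lambda_jT)$ and enlarges $T+1$ by a bounded factor. For large $M$, both effects are absorbed by the weaker exponential weight at scale $\Lambda_{j+1}$.

For $n=4$ and $b=0$, move all fields to one site. The on-site monomial vanishes because $\psi$ has two components. We may thus assume $b\ge1$, and (3.2) is at most $16M^{-1/2}$.

For $n=2$, two moves leave a term with $b=2$ and a term with symbol $\nu(t)\epsilon+i\sum_\mu\nu_\mu(t)\sin k_\mu$. Since $\mathcal LW=0$, we have $\nu(t)=O(t^2)$ and $\nu_\mu(t)=O(t)$. On the smaller disc, Schwarz's lemma gains factors $M^{-2}$ and $M^{-1}$ respectively. Each of these contributions is therefore $O(M^{-3/4})$. ∎

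**Proposition 1.** *There are analytic functions $\beta_c(\lambda)$ and $r(\lambda)$, real for real $\lambda$, such that $\sup_j\|W^{(j)}\|_j\le C|\lambda|$.*

*Proof.* Put $u_j=\mathcal LW^{(j)}$ and $v_j=W^{(j)}-u_j$. The map $\mathcal T_1$ changes a quadratic action only by a constant. Hence

$$
u_{j+1}=u_j+\mathcal L(\mathcal T_1v_j+N_j),\qquad v_{j+1}=(1-\mathcal L)(\mathcal T_1v_j+N_j),
$$

where $N_j$ is analytic and $\|N_j\|_{j+1}\le C_M\|W^{(j)}\|_j^2$. Fix $M$ so large that Lemmas 1 and 2 and (3.1) give

$$
\|(1-\mathcal L)\mathcal T_1v\|_{j+1}\le\tfrac14\|v\|_j,\qquad\|u\|_j\le\tfrac14\|u\|_{j+1}\quad(u=\mathcal Lu).
$$

Solve the equation for $v_j$ forwards, and that for $u_j$ backwards:

$$
u_j=-\sum_{i\ge j}\mathcal L(\mathcal T_1v_i+N_i).
$$

On bounded sequences, the linearized system is triangular and invertible. The implicit function theorem gives a unique small solution, analytic in $(v_0,r)$ and of norm $O(\|v_0\|_0)$. In particular it determines $u_0=\mathcal U(v_0,r)$. We have $\mathcal U(0,r)=0$, and the differential of $\mathcal U$ at $v_0=0$ vanishes on quadratic actions.

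It remains to solve the eight equations

$$
\mathcal LW^{(0)}=\mathcal U\big((1-\mathcal L)W^{(0)},r\big)
$$

for $(\beta_c,r)$. They hold at $\lambda=0$, $\beta_c=\beta_0$, $r=0$. At this point a variation of $r$ changes $(\nu_0,\nu_1,\nu_2)$ by $-\delta r$ and leaves $\nu$ fixed. A variation of $\beta_c$ changes $\nu$, by (2.7). The Jacobian is thus invertible. For real $\lambda$ all position-space data are real, so uniqueness implies that the solution is real. ∎

## 4. The infinite-volume free energy

### 4.1 The flow equation

For $\Lambda_{j+1}\le\Lambda\le\Lambda_j$ with $j\ge1$, define $W_\Lambda$ by integrating $W^{(j)}$ with covariance $(\chi_{\Lambda_j}-\chi_\Lambda)D^{-1}$. Let $\hat W_n$ be its antisymmetric momentum-space kernels, and let $\hat W_0$ be the accumulated constant per site. We consider them for $y\in\Lambda\Omega_n$, where

$$
\Omega_n=\Big\{y=(q_1,\dots,q_n,t):\ \sum q_i=0,\ |q_i|\le2,\ |t|\le\rho\Big\}.
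$$

Write $u=O_*(\Lambda^s)$ if $|\partial_y^\kappa u|\le C_\kappa\Lambda^{s-|\kappa|}$ on this set for every multi-index $\kappa$. Proposition 1, Lemma 1 and Cauchy's estimate give

$$
\hat W_n=O_*(\Lambda^{2-n/2+n/8}),\qquad n\ge2.\tag{4.1}
$$

Put $\dot C=-(\Lambda\partial_\Lambda\chi_\Lambda)D^{-1}$. The convergent series defining $W_\Lambda$ satisfies the flow equation [13]

$$
\Lambda\partial_\Lambda\hat W_n=c_n\!\int\! d^2k\,\dot C(k)\hat W_{n+2}(k,-k,q)+\!\!\sum_{n_1+n_2=n+2}\!\!c_{n_1n_2}\,{\rm Alt}\big[\hat W_{n_1}(q',k)\dot C(k)\hat W_{n_2}(-k,q'')\big].\tag{4.2}
$$

Component indices are contracted, the $c$'s are combinatorial constants, $n_1,n_2\ge2$, and $k=-\sum q'_i$ in the last sum. We call the two contributions the loop part and the tree part. For fixed $n$ and small $\Lambda$ there are no umklapp processes. The tree part vanishes near $q=0$, because $\dot C$ vanishes near $k=0$.

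A *term of type $(a,p)$* is a function

$$
\Lambda^a(\log\Lambda)^p\,v(y/\Lambda),\qquad a\in\mathbb Z,\quad v\in C^\infty,\quad v(-y)=(-1)^av(y).
$$

Homogeneous polynomials of degree $a$ are terms of type $(a,0)$.

Let $D_1$ be the part of $D$ that is linear in $(k,t)$. Expanding $D^{-1}$ around $D_1^{-1}$ shows that $\dot C$ has an asymptotic expansion in terms of types $(a,0)$, $a\ge-1$. Types add under multiplication, and a loop integration raises $a$ by two.

**Lemma 3.** *Let $s\notin\mathbb Z$. Suppose that $\Lambda\partial_\Lambda u$ is a finite sum of terms with $a\ge0$, plus $O_*(\Lambda^s)$. Then so is $u$, and the equation holds term by term. Apart from a polynomial in $y$, the terms of $u$ arise as follows. A term $\Lambda^a(\log\Lambda)^pv(y/\Lambda)$ produces terms of types $(a,p')$ with $p'\le p$, and the term*

$$
\frac{(\log\Lambda)^{p+1}}{p+1}\,v^{[a]}(y),
$$

*where $v^{[a]}$ is the Taylor component of $v$ of degree $a$.*

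*Proof.* Integrate from a fixed $\Lambda_*$ down to $\Lambda$. Any smooth function of $y$ that is independent of $\Lambda$ is a polynomial plus $O_*(\Lambda^s)$. This covers the initial value.

For a given term, write $v=\sum_{b\le a}v^{[b]}+\tilde v$. The components with $b<a$ integrate explicitly to terms of types $(a,p')$, $p'\le p$. The component with $b=a$ gives the extra logarithm. The integral of the part containing $\tilde v$ converges at $\Lambda=\infty$, and its primitive is

$$
-\Lambda^a\int_0^1(\log\Lambda-\log\theta)^p\,\theta^{-a-1}\,\tilde v(\theta y/\Lambda)\,d\theta .
$$

This is a sum of terms of the stated types and parity.

For the error, subtract its Taylor polynomial of degree less than $s$. The coefficient of degree $b$ is $O(\Lambda^{s-b})$, and it integrates to a constant plus $O(\Lambda^{s-b})$. The Taylor remainder integrates to $O_*(\Lambda^s)$. ∎

### 4.2 Expansion of the vertices

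We shall use the following form of the Pauli principle:

> (P) A nonzero antisymmetric polynomial kernel with $n$ legs has degree at least $n-2$ in the momenta.

Indeed, extend the kernel off the plane $\sum q_i=0$ by symmetric projection. It is then a combination of products of $n$ distinct fields $\partial^\kappa\psi_a$, and at most two of these are undifferentiated.

**Proposition 2.** *Each $\hat W_n$ has an expansion to all orders, with $O_*$ remainders, in terms satisfying*

$$
a\ge2p+n/2 .\tag{4.3}
$$

*For $n=2$ we also have $a\ge2$.*

*Proof.* We prove the statement for all $n\ge2$ with remainder $O_*(\Lambda^{2-n/2+s})$, for $s=\frac18,\frac38,\frac58,\dots$ in turn. The first case is (4.1).

Assume the statement for $s$. For large $n$, the statement for $s+\frac14$ is again (4.1). We now descend in $n$. The loop part of (4.2) has the required expansion because $\hat W_{n+2}$ does. In the tree part, the remainder of one factor is multiplied by the other factor, which gains at least $\Lambda^{1/4}$ by (4.1). So the tree part has the required expansion too, and Lemma 3 applies.

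It remains to check (4.3).

- A term of the loop part satisfies $a\ge2p+(n+2)/2+1$. It can therefore acquire one more logarithm.
- A term of the tree part satisfies $a\ge2p+(n_1+n_2)/2-1=2p+n/2$. It vanishes near $y=0$, so it acquires no extra logarithm.
- For $n\ge4$, the polynomial in Lemma 3 has degree at least $n-2\ge n/2$, by (P).
- For $n=2$, the right-hand side of (4.2) has only terms with $a\ge3$. Polynomial terms of degree zero or one are excluded by (4.1).

Finally, the equation for $\hat W_0$ has only a loop part, with $a\ge\max(3,2p+2)$. Lemma 3 gives (4.3) in this case as well. ∎

### 4.3 Proof of Theorem 1

For small real $t\ne0$, choose $\Lambda$ with $\rho/2\le|t|/\Lambda\le\rho$. The remaining covariance $\chi_\Lambda D^{-1}$ satisfies the hypotheses of Lemma 1 uniformly. It does so also for complex $t$ within a distance $c\Lambda$ of this range. Since $h_j\to\infty$, the last step converges when $t$ is small.

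Only finitely many steps have been performed. Hence all four $L^{-2}\log|Z_\alpha|$ have the same limit, and (2.6) gives

$$
F=F_{\rm an}(t)+\frac12\int\frac{d^2k}{(2\pi)^2}\log\det D(k,t)+\hat W_0+F^{\rm IR}.\tag{4.4}
$$

Here $F_{\rm an}$ is analytic at $t=0$, and $F^{\rm IR}$ is the constant produced by the last step. The right-hand side is analytic in $\lambda$ and in $t\ne0$.

*The last step.* Multiply each $\hat W_n$ by $\theta^n$. By Lemma 1, $F^{\rm IR}$ remains analytic and $O(\Lambda^2)$ for $|\theta|\le c\Lambda^{-1/8}$. Graphs whose vertices have more than $8s$ legs in total therefore contribute $O_*(\Lambda^{2+s})$. Only finitely many graphs are left, and we insert Proposition 2 in each of them. For a connected graph with $V$ vertices and $I=\sum n_v/2$ lines, the resulting terms satisfy

$$
a\ge\sum_v(2p_v+n_v/2)-I+2(I-V+1)\ge2p+2 .\tag{4.5}
$$

*The Gaussian integral.* Split it using $\chi_\Lambda$ and $1-\chi_\Lambda$. Expand the first part directly, and apply Lemma 3 to the second. The only logarithm in the integrands is the constant $2\log\Lambda$ coming from $\log\det D_1$. Thus $p\le1$, and $p=1$ occurs only for $a\ge2$.

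For real $\lambda$, an area-preserving linear change of coordinates makes $\det D_1$ proportional to $k^2+m^2$, with $m$ proportional to $t$. The first singular term comes from this integral alone, and

$$
f_{2,1}t^2=-m^2/4\pi .\tag{4.6}
$$

At $\lambda=0$, (2.7) gives $m=4t$.

*Conclusion.* We have expanded $F$ in terms with $2p\le a$. Now set $\Lambda=|t|/\rho$. The parity condition gives

$$
\Lambda^av(t/\Lambda)=t^a\rho^{-a}v(\rho)
$$

for both signs of $t$. This proves (2.1).

The $O_*$ bounds give an expansion of the same kind for each $t$-derivative, and integration identifies it with the termwise derivative. All estimates are uniform for complex $\lambda$. So the coefficients are analytic, and the expansion can be differentiated in $\lambda$. ∎

## 5. The $T\bar T$ operator and the leading logarithms

In this section $\lambda$ is real. All series are formal, and each coefficient involves a finite algebraic calculation.

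### 5.1 The coupling $g$

The $k$-dependent part of $D_1$ is a pencil of symmetric matrices with two distinct roots, so it can be diagonalized by a complex linear change of fields. In the coordinates used for (4.6), the quadratic action becomes

$$
\int d^2x\,(\mathcal K+\mu\psi\bar\psi),\qquad\mathcal K=\psi\bar\partial\psi+\bar\psi\partial\bar\psi,\qquad\mu^2=-m^2 .
$$

From now on $\psi,\bar\psi$ denote the two components. The Boltzmann weight is the exponential of the action, and the stress tensor in its standard normalization is

$$
T=\pi\psi\partial\psi,\qquad\bar T=\pi\bar\psi\bar\partial\bar\psi .
$$

For $n=4$, the right-hand side of (4.2) has only terms with $a\ge3$. Hence $\hat W_4$ is a fixed polynomial $P_4$ of degree two, up to $O_*(\Lambda^{5/2})$. By (P), $P_4$ is a combination of the six monomials $\psi\bar\psi AB$, where $A$ and $B$ are distinct members of $\{\partial\psi,\bar\partial\psi,\partial\bar\psi,\bar\partial\bar\psi\}$. Five of them contain $\bar\partial\psi$ or $\partial\bar\psi$, and vanish by the field equations. The sixth is proportional to $T\bar T$. We define $g$ by

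$$
P_4=\int d^2x\,\big(g\,T\bar T+\text{the five redundant monomials}\big).\tag{5.1}
$$

### 5.2 A one-loop equation

Call a term *extremal* if equality holds in (4.3). By (4.5) and the discussion of the Gaussian integral, $f_{2p,p}$ for $p\ge2$ comes entirely from the extremal terms of $\hat W_0$.

Let $W^{\rm ex}$ be the sum of the extremal terms, omitting the constant with $n=p=0$. Replace $\log\Lambda$ in it by an independent variable $\ell$. We grade the terms by their *order* $p+n/2-1\ge1$, which adds in the tree part of (4.2).

By the counting in Proposition 2, at fixed $\ell$ the action $W^{\rm ex}$ satisfies (4.2) with the loop part omitted and $D$ replaced by $D_1$. For $|q_i|\ll\Lambda$ the tree part vanishes. There each extremal term is independent of $\Lambda$, homogeneous, and smooth at $y=0$, so it is a polynomial.

These polynomials define a local action $V(\ell)$, and (P) gives $V(0)=P_4$. By induction on the order, $W^{\rm ex}$ is the sum of the tree graphs with vertices $V(\ell)$ and lines $(1-\chi_\Lambda)D_1^{-1}$.

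By Lemma 3, $\partial_\ell V$ is the $\Lambda$-independent Taylor component of the loop part of (4.2), evaluated on $W^{\rm ex}$. Closing a tree with $\dot C$ gives the $\Lambda$-derivative of a one-loop graph. Graphs with a line outside the loop vanish near $q=0$. The others are the rings in

$$
\tfrac12\,\Lambda\partial_\Lambda{\rm Tr}\log\big(1+(1-\chi_\Lambda)D_1^{-1}V''\big),
$$

where $V''$ is the Hessian.

The relevant Taylor coefficient $I(k,\Lambda)$ of a ring integrand is homogeneous of degree $-2$. It vanishes near $k=0$ and is independent of $\Lambda$ for large $k$. Therefore $\Lambda\partial_\Lambda I=-{\rm div}(kI)$, and its integral is minus the angular integral of the integrand without cutoff.

Accordingly, for an operator $X$ whose symbol has component $X_{-2}$ of degree $-2$ at large $k$, put

$$
{\rm Res}\,X=\int d^2x\oint_{|k|=1}\frac{d\theta}{(2\pi)^2}\,{\rm tr}\,X_{-2}(x,k).
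$$

Define the total action

$$
\mathcal S(\ell)=\int(f_{2,1}t^2\ell+\mathcal K+\mu\psi\bar\psi)+V(\ell).
$$

Using (4.6) for the free contribution, we have shown that

$$
\partial_\ell\mathcal S=\mathcal R[\mathcal S]:=-\tfrac12{\rm Res}\log\mathcal S''.\tag{5.2}
$$

The constant term of $\mathcal S(\ell)$ per unit area is $\sum_{p\ge1}f_{2p,p}t^{2p}\ell^p$.

### 5.3 Changes of variables

The functional Res is the noncommutative residue. It vanishes on commutators and on differential operators [19]. Thus ${\rm Res}\log$ is additive on products, and it vanishes on a differential operator that equals the identity at order zero.

Consider local, odd substitutions $\Phi$ that equal the identity at order zero. Write $X\approx0$ if $X=\int R\cdot\mathcal S'$, where $R$ is local, odd and of positive order. After integration by parts, this includes expressions of positive order that vanish by the field equations and their derivatives.

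With $J=\Phi'$, the chain rule gives

$$
(\mathcal S\circ\Phi)''=J^T(\mathcal S''\circ\Phi)J+(\mathcal S'\circ\Phi)\cdot\Phi''.
$$

The factors $J$ do not contribute to ${\rm Res}\log$. Consequently

$$
\mathcal R[\mathcal S\circ\Phi]=\mathcal R[\mathcal S]\circ\Phi+\int R_\Phi\cdot(\mathcal S'\circ\Phi)\tag{5.3}
$$

for some local $R_\Phi$ of positive order.

**Lemma 4.** *Suppose that $\partial_\ell\tilde{\mathcal S}\approx\mathcal R[\tilde{\mathcal S}]$ and $\mathcal S(0)=\tilde{\mathcal S}(0)\circ\Phi_0$. Then $\mathcal S(\ell)$ and $\tilde{\mathcal S}(\ell)$ have the same constant term.*

*Proof.* Write $\partial_\ell\tilde{\mathcal S}=\mathcal R[\tilde{\mathcal S}]+\int R\cdot\tilde{\mathcal S}'$. Solve $\partial_\ell\Phi=R_\Phi-R\circ\Phi$, with $\Phi(0)=\Phi_0$, as a power series in $\ell$. By (5.3), $\tilde{\mathcal S}\circ\Phi$ solves (5.2), and by uniqueness it equals $\mathcal S$. The substitution $\Phi$ fixes the zero field, so it preserves the constant term. ∎

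### 5.4 Proof of Theorem 2

Consider the three-parameter family

$$
\tilde{\mathcal S}=\int(\mathcal E+\mathcal K+\mu\psi\bar\psi+GQ),\qquad Q=\psi\bar\partial\psi\,\bar\psi\partial\bar\psi-\psi\partial\psi\,\bar\psi\bar\partial\bar\psi .
$$

*Initial condition.* Take $\mathcal E=0$ and $G=-\pi^2g$. By (5.1),

$$
P_4-G\int Q=2\int(R\,\bar\partial\psi+\bar R\,\partial\bar\psi),
$$

where $R$ and $\bar R$ are $\psi\bar\psi$ times a first derivative. The substitution $(\psi,\bar\psi)\mapsto(\psi+R,\bar\psi+\bar R)$ produces this difference from $\mathcal K$ and leaves $\psi\bar\psi$ unchanged. All further terms have $n\ge6$ legs and $n/2$ derivatives, so they vanish by (P). Hence $\mathcal S(0)=\tilde{\mathcal S}(0)\circ\Phi_0$.

*The Hessian.* Introduce the one-forms

$$
\omega=dz+G\bar\psi\,d\bar\psi,\qquad\bar\omega=d\bar z+G\psi\,d\psi,
$$

where $dz$ and $d\bar z$ commute with the fields. Define $e$, $\mathcal D$ and $\bar{\mathcal D}$ by $\omega\wedge\bar\omega=e\,dz\wedge d\bar z$ and $d=\omega\mathcal D+\bar\omega\bar{\mathcal D}$. Put $N=1+G\mu\psi\bar\psi$. Then

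$$
e=1+G\mathcal K+G^2Q,\qquad\tilde{\mathcal S}=\int\big[\mathcal E+(Ne-1)/G\big].
$$

The form $N\omega\wedge\bar\omega$ is reparametrization covariant if $z,\bar z$ are regarded as fields. We may therefore accompany a variation $(\eta,\bar\eta)$ of the fermions by

$$
\delta z=-G\bar\psi\bar\eta,\qquad\delta\bar z=-G\psi\eta .
$$

Restoring the original coordinates turns this into a local variation of the fermions alone, with linear part $1+O(G)$. By the argument leading to (5.3), it gives the same $\mathcal R$ up to terms $\approx0$.

The exact increments are

$$
\delta\omega=G(2\bar\eta\,d\bar\psi+\bar\eta\,d\bar\eta),\qquad
\delta\bar\omega=G(2\eta\,d\psi+\eta\,d\eta),\qquad
\delta N=G\mu(\eta\bar\psi+\psi\bar\eta+\eta\bar\eta).
$$

The first variation gives the field equations

$$
\bar{\mathcal D}\psi=-\tfrac\mu2\bar\psi,\qquad\mathcal D\bar\psi=\tfrac\mu2\psi .\tag{5.4}
$$

The second variation is $Ne(\eta\bar{\mathcal D}\eta+\bar\eta\mathcal D\bar\eta)+B\eta\bar\eta$. With $Y=\mathcal D\psi\,\bar{\mathcal D}\bar\psi$,

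$$
B=e\big[\mu+4GN(Y+\mathcal D\bar\psi\,\bar{\mathcal D}\psi)+2G\mu(\mathcal D\bar\psi\,\bar\psi+\bar{\mathcal D}\psi\,\psi)\big].
$$

Using (5.4), this reduces to $B=Ne(\mu+4GY)$.

*The residue.* The diagonal blocks of the Hessian contribute nothing to ${\rm Res}\log$. To see this, put $k_\pm=k_1\pm ik_2$. In the expansion of one block, only powers of $k_+$ occur in denominators. The terms of degree $-2$ are thus $k_-^jk_+^{-j-2}$ with $j\ge0$, and their angular averages vanish. The other block is analogous.

The off-diagonal part has degree $-1$ relative to the diagonal part. Only its square contributes, and only through the leading symbol. The angular integral is inversely proportional to the determinant of the vector fields $Ne\bar{\mathcal D}$ and $Ne\mathcal D$, as follows from

$$
\oint\frac{d\theta}{2\pi}\,\frac1{(1+c\,e^{2i\theta})(1+c'e^{-2i\theta})}=\frac1{1-cc'} .
$$

Relative to $(\bar\partial,\partial)$, this determinant is $N^2e$. Since $Y^2=0$, we obtain

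$$
\mathcal R[\tilde{\mathcal S}]\approx\frac1{4\pi}\int\frac{B^2}{N^2e}\approx\frac1{4\pi}\int e\,(\mu^2+8G\mu Y).
$$

Two identities simplify this expression. From $\int d\bar\psi\wedge d\psi=0$ and (5.4) we get

$$
G\int eY\approx\tfrac14G\mu^2\int\psi\bar\psi .
$$

A constant rescaling of the fields gives

$$
G\int(\mathcal K+\mu\psi\bar\psi+2GQ)\approx0 .
$$

Therefore

$$
\mathcal R[\tilde{\mathcal S}]\approx\frac{\mu^2}{4\pi}\int\big(1+G\mu\,\psi\bar\psi-G^2Q\big).
$$

*Solution.* Lemma 4 applies provided that

$$
\partial_\ell\mathcal E=\frac{\mu^2}{4\pi},\qquad\partial_\ell\mu=\frac{G\mu^3}{4\pi},\qquad\partial_\ell G=-\frac{G^2\mu^2}{4\pi}.
$$

The product $G\mu$ is conserved. Put $X=\mu(0)^2\ell/4\pi=f_{2,1}t^2\ell$. With $G(0)=-\pi^2g$, the solution is

$$
\mu(\ell)=\frac{\mu(0)}{1+\pi^2gX},\qquad\mathcal E(\ell)=\frac X{1+\pi^2gX}.
$$

Expanding $\mathcal E$ in powers of $\ell$ gives (2.2). ∎

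This agrees, including sign and normalization, with Eq. (5.6) of Smirnov and Zamolodchikov [11], whose parameter is $\alpha=-\pi^2g$.

## 6. The $T\bar T$ coupling on the square lattice

We now prove Theorem 3.

### 6.1 First order

At $\lambda=0$ the interaction vanishes, so $g(0)=0$. Differentiating $F(\beta_c(\lambda)+t,\lambda)$ at $\lambda=0$ gives

$$
\langle\sigma_{X_i}\rangle+(\partial_i\beta_c)\,\partial_\beta F(\beta_0+t,0).
$$

The last term contains only single logarithms. Theorems 1 and 2, together with $\pi^2f_{2,1}(0)^2=16$, yield the general formula

$$
\frac{\partial g}{\partial\lambda_i}(0)=-\frac1{16}\times\Big(\text{coefficient of }t^4\log^2|t|\text{ in }\langle\sigma_{X_i}\rangle\Big),\tag{6.1}
$$

where the average is taken in the nearest-neighbor model.

For $t>0$, put $k_0=\sinh^{-2}2\beta$ and $\kappa=1-k_0^2=8\sqrt2\,t+O(t^2)$. The first- and second-neighbor correlations are [17]

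$$
C_{10}=\sqrt{1+k_0}\,\Big[\frac12+\frac{1-k_0}\pi\mathbf K(k_0)\Big],\qquad C_{11}=\frac2\pi\mathbf E(k_0),
$$

where $\mathbf K$ and $\mathbf E$ are the complete elliptic integrals. Both correlations are linear in $\log\kappa$, with coefficients

$$
-\frac{\kappa}{2\pi\sqrt{1+k_0}}\Big(1+\frac\kappa4+\frac{9\kappa^2}{64}+\cdots\Big)
\quad\text{and}\quad
-\frac\kappa{2\pi}\Big(1+\frac{3\kappa}8+\frac{15\kappa^2}{64}+\cdots\Big)
$$

respectively. In particular $\partial g/\partial K_2(0)=0$.

Spins around one face obey the Pfaffian rule [20], so the plaquette average is $2C_{10}^2-C_{11}^2$. Using $2/(1+k_0)=1+\kappa/4+\kappa^2/8+\cdots$, its coefficient of $\log^2\kappa$ is

$$
\frac{\kappa^2}{4\pi^2}\Big[\Big(1+\frac{3\kappa}4+\frac{38\kappa^2}{64}\Big)-\Big(1+\frac{3\kappa}4+\frac{39\kappa^2}{64}\Big)+O(\kappa^3)\Big]=-\frac{64}{\pi^2}\,t^4+O(t^5).
$$

The cancellation at orders $t^2$ and $t^3$ is an independent check of the bound $2p\le n$. By (6.1), $\partial g/\partial K_4(0)=4/\pi^2$.

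For the third-neighbor coupling, let $\sigma_e$ denote a bond variable. Kramers–Wannier duality gives

$$
\Big\langle\prod_e(\cosh2\beta-\sigma_e\sinh2\beta)\Big\rangle_\beta=\Big\langle\prod_e\sigma_{e^*}\Big\rangle_{\beta^*},\qquad\beta^*-\beta_0=-t+O(t^2).
$$

Two opposite edges of a plaquette are dual to two consecutive collinear edges. Since $\sinh2\beta_0=1$, the correlation $\langle\sigma_0\sigma_{2e_1}\rangle$ has the same coefficient of $t^4\log^2|t|$ as the plaquette. There are two axis directions, so $\partial g/\partial K_3(0)=8/\pi^2$. This proves (2.3).

### 6.2 The free-fermion surface

For $K_3=0$ the model is an eight-vertex model with weights

$$
w_{1,2}=e^{\pm2\beta+2K_2+K_4},\qquad w_3=w_4=e^{-2K_2+K_4},\qquad w_5=\dots=w_8=e^{-K_4}.
$$

The free-fermion condition $w_1w_2+w_3^2=2w_5^2$ is equivalent to

$$
\delta:=K_4+\tfrac14\log\cosh4K_2=0,
$$

and it does not involve $\beta$. When it holds, the solution of Fan and Wu [21] is $F=\frac12\int\frac{d^2k}{(2\pi)^2}\log P$, with

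$$
P=w_1^2+w_2^2+2w_3^2-2w_3(w_1-w_2)(\cos k_1+\cos k_2)+4(w_3^2-w_5^2)\cos k_1\cos k_2 .
$$

At $k=0$ this equals $(w_1-w_2-2w_3)^2$. For small $K_2$, the function $P$ therefore has a single nondegenerate zero in $(k,\beta)$ near $\beta_0$. That zero must lie at $\beta_c$, where $F$ is singular by Theorem 1.

The analysis of the Gaussian integral in Sec. 4.3 shows that only single logarithms occur. Hence $f_{4,2}=0$, and $g$ vanishes on the surface $\delta=0$. Since $g$ is analytic, it is divisible by $\delta$. The value $\partial g/\partial K_4(0)=4/\pi^2$ then gives (2.4). ∎

## 7. Concluding remarks and open issues

At weak coupling, the absence of $T\bar T$ is a condition of codimension one. In any family that contains $K_3$ or $K_4$, the zero set of $g$ is a smooth hypersurface through the nearest-neighbor model. Off this hypersurface every power of $\log|t|$ occurs, so a scaling Ansatz with a single logarithm is not valid.

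For the model with first- and second-neighbor interactions only,

$$
f_{4,2}=-\frac{128}{\pi^2}K_2^2+O(K_2^3).
$$

Its specific heat thus has a correction $t^2\log^2|t|$ that is absent from Onsager's solution. Theorem 2 also gives amplitude relations with no free parameter, the first of which is

$$
f_{6,3}\,f_{2,1}=f_{4,2}^2 .
$$

The proofs require small $\lambda$ and zero magnetic field. They give an asymptotic expansion and make no claim about its convergence. They do not address the conjectures of [2] on operators of the spin family. It would be interesting to extend the expansion to the susceptibility, and to decide whether $g$ is positive for every nonplanar ferromagnetic pair interaction.
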